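# Simple higher-rank graph C\*-algebras are classifiable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every simple crossed product of a separable AF algebra by $\mathbb Z^k$ is elementary or $\mathcal Z$-stable. The AF algebra need not be simple, unital or $\mathcal Z$-stable, and no outerness or freeness is assumed. It follows that every simple twisted $k$-graph algebra has nuclear dimension at most one and falls under the Elliott classification theorem. We also characterise the properly infinite vertex projections of a not necessarily simple $k$-graph algebra in terms of graph traces.

## 1. Introduction

A simple graph C\*-algebra is AF or purely infinite [KPR], and so is classifiable. We show that simple C\*-algebras of the $k$-graphs of [KP] are classifiable for every $k$. They are known to be nuclear and to satisfy the UCT, so the issue is absorption of the Jiang–Su algebra $\mathcal Z$.

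### Previous results

*Higher-rank graphs.* A simple $k$-graph algebra is stably finite exactly when the graph has a faithful graph trace [CHS, PSS1]. Rank-two Bratteli diagrams give A$\mathbb T$ algebras [PRRS]. Pask, Sierakowski and Sims [PSS1] proved the stably finite/purely infinite dichotomy for unital algebras, and in general under an almost unperforation hypothesis. Pask [P] treats nuclear dimension in the purely infinite case.

*Groupoids.* By [G2], a minimal amenable ample groupoid has comparison, and is purely infinite if it has no invariant measure. This settles the traceless case for aperiodic $k$-graphs, which I do not claim as new. By [G1], a minimal amenable *principal* ample groupoid with an invariant measure is almost finite, which gives $\mathcal Z$-stability [MW]; see also [G3].

Almost finiteness forces the points with nontrivial isotropy to be null for every invariant measure, and this fails for $k$-graphs. For example, take vertices $v_0,v_1,\dots$, a loop of degree $e_2$ at each, and $4^{j+1}$ edges of degree $e_1$ from $v_{j+1}$ to $v_j$. Let the factorisation rule permute these edges by one $(j+2)$-cycle. This rank-two Bratteli diagram is cofinal and aperiodic, but its periodic paths have positive measure.

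*Crossed products.* Theorem A below is known for free minimal Cantor systems [Sz] and for noncommutative tori [BKR]. For simple unital $\mathcal Z$-stable coefficient algebras it follows from the equivariant $\mathcal Z$-stability theorem of OpenAI, reproved and extended by Gardella [Ga].

### New results

An algebra is *elementary* if it is the algebra of compact operators on some Hilbert space. Traces on C\*-algebras are densely defined and lower semicontinuous.

**Theorem A.** *Let $\mathbb Z^k$ act on a separable AF algebra $B$. If $B\rtimes\mathbb Z^k$ is simple, then it is elementary or $\mathcal Z$-stable.*

**Theorem B.** *Let $A$ be a separable simple C\*-algebra with an action $\gamma$ of $\mathbb T^k$ whose fixed-point algebra is AF. For example, $A$ may be any simple twisted algebra $C^*(\Lambda,c)$ of a finitely aligned $k$-graph.*

1. *$A$ is nuclear, satisfies the UCT, is elementary or $\mathcal Z$-stable, and has nuclear dimension at most one.*
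2. *$A$ has stable rank one if it has a nonzero trace, and is purely infinite otherwise.*
3. *If $A$ has a nonzero trace, then $A$ has real rank zero if and only if every trace is $\gamma$-invariant.*
4. *$A$ is AF if and only if it has a nonzero trace, every trace is $\gamma$-invariant, $K_0(A)$ is torsion-free and $K_1(A)=0$.*

For simple algebras, part 4 answers the title question of [ES] in terms of $K$-theory and traces.

Let $\Lambda$ be row-finite with no sources. An *extended graph trace* is a function $t:\Lambda^0\to[0,\infty]$ with $t(v)=\sum_{\mu\in v\Lambda^m}t(s(\mu))$ for all $v$ and $m$.

**Theorem C.** *For such $\Lambda$, with no simplicity assumption, a vertex projection $p_v\in C^*(\Lambda,c)$ is properly infinite if and only if no extended graph trace has $t(v)=1$.*

To my knowledge, the stably finite case of Theorem B(1) was open even for untwisted $2$-graphs. Theorem A also covers twists of periodic graphs, and does not require an invariant diagonal in $B$.

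### Method

Pask, Rennie and Sims [PRS] showed that gauge-invariant traces are combinatorial data on the AF core, namely graph traces. Each one yields a semifinite von Neumann algebra that plays the role of the crossed product by the gauge action. They compute indices in that algebra and relate them to $K_0$ of the core.

We use a similar algebra, a semifinite completion of $C^*(\Lambda)\rtimes\mathbb T^k$, to build approximately central matrix algebras, one trace at a time (§6). We glue these using §5. The construction keeps the leftover projection inside the AF algebra, where a comparison theorem for $K_0$ absorbs it (§§3–4). None of the 2026 preprints cited above is used in the proofs.

## 2. Conventions and quoted results

Write $G=\mathbb Z^k$, let $|g|$ be the sup norm, and put $Q_r=\{g:|g|\le r\}$. Let $\alpha$ be an action of $G$ on $B=\overline{\bigcup B_l}$, where the $B_l$ are increasing and finite-dimensional. Put $A=B\rtimes G$, with canonical unitaries $u_g$. Elements of $Bu_g$ are *homogeneous of degree $g$*. All crossed products are C\*-crossed products, $\precsim$ is Cuntz subequivalence, and order zero maps are completely positive and contractive.

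The group $K=K_0(B)$ is unperforated and has Riesz decomposition. For $x,y\in K^+$, write $x\preccurlyeq y$ if there are finitely many $x_g\in K^+$ with
$$x=\sum x_g,\qquad \sum\alpha_gx_g\le y .$$
This is a preorder compatible with addition. For projections, $[r]\preccurlyeq[q]$ implies $r\precsim q$ over $A$. A *weight* is an additive $G$-invariant map $K^+\to[0,\infty]$ vanishing at $0$.

We use the following results.

**(F1)** [OPR, Proposition 2.1], applied to $(K^+,\preccurlyeq)$. Suppose that $x\preccurlyeq my$ for some $m$, and that $\lambda(x)<1$ for every weight with $\lambda(y)=1$. Then $(N+1)x\preccurlyeq Ny$ for some $N\geq1$.

**(F2)** Order zero maps on $M_n$ have a functional calculus and lift along surjections, since the cone over $M_n$ is projective; see [WZ]. Hence asymptotically order zero maps are asymptotically equal to order zero maps.

**(F3)** [HO, Theorem 4.1]. Let $D\ne\mathbb C$ be simple, separable, unital and nuclear. Suppose that for every $n$ and every nonzero $a\in D_+$ there is an asymptotically central sequence of order zero maps $\psi_m:M_n\to D$ with $1-\psi_m(1)\precsim a$. Then $D$ is $\mathcal Z$-stable.

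**(F4)** [SW1, Theorem A]. Let $M\cong M\bar\otimes\mathcal R$ be a von Neumann algebra with separable predual, where $\mathcal R$ is the hyperfinite II$_1$ factor. Every action $\alpha$ of a countable amenable group on $M$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal R}$.

**(F5)** [CFW]. Off a null set, the orbit relation of a nonsingular action of a countable amenable group is an increasing union of Borel equivalence relations with finite classes.

We also use the invariance of $\mathcal Z$-stability under stable isomorphism [TW].

## 3. Comparison in $K_0(B)$

Simplicity is not assumed in this section. For Cantor systems, matching arguments combined with growth estimates appear in [DZ, N]. The additional difficulty here is that $K$ need not be a lattice.

Write $K=\varinjlim\mathbb Z^{V_l}$, using the Bratteli diagram. Each $x\in K^+$ is represented at all late levels by compatible nonnegative vectors $(x(w))_{w\in V_l}$. Any finite set of relations in $K$ holds coordinatewise at all late levels.

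For $a,u\in K^+$ and $\theta\in\mathbb N$, say that *$u\ge\theta$ on $a$* if, at some level, $a(w)>0$ implies $u(w)\ge\theta$. This then holds at every later level, so it does not depend on the representatives.

Fix $x,y\in K^+$. For a finite symmetric set $F\subset G$, call $a\in K^+$ an *$F$-remainder* if there are $x_g\in K^+$ with
$$x=a+\sum_{g\in F}x_g,\qquad m:=\sum_{g\in F}\alpha_gx_g\le y .$$

**Lemma 3.1.** *Put $X=\sum_{g\in F+F}\alpha_gx$ and $Y=\sum_{g\in F}\alpha_gy$. If $Y\ge\theta$ on some $F$-remainder, then $X\ge\theta$ on some $F$-remainder.*

*Proof.* Every $m$ as above satisfies
$$\sum_{g\in F}\alpha_{-g}m\le X. \tag{1}$$
Suppose that the conclusion fails. Let $a_0$ be the given remainder and $m_0$ its associated element. Let $g_1,g_2,\dots$ list each element of $F$ infinitely often. Fix representatives of $a_0$, $X$ and the $\alpha_gy$, $g\in F$.

Given $a_{t-1}$ and $m_{t-1}$, choose a level $l_t>l_{t-1}$ at which $\alpha_{-g_t}m_{t-1}$ and $\alpha_{-g_t}(y-m_{t-1})$ have nonnegative representatives whose sum is the representative of $\alpha_{-g_t}y$. At that level, let $c_t$ be the coordinatewise minimum of $a_{t-1}$ and $\alpha_{-g_t}(y-m_{t-1})$. Put
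$$a_t=a_{t-1}-c_t,\qquad m_t=m_{t-1}+\alpha_{g_t}c_t .$$
Then $a_t$ is an $F$-remainder, and we carry its representative forward. For $w\in V_{l_t}$,
$$a_t(w)>0\ \Longrightarrow\ (\alpha_{-g_t}y)(w)=(\alpha_{-g_t}m_t)(w). \tag{2}$$

The finite sets $W_t=\{w\in V_{l_t}:a_t(w)>0,\ X(w)<\theta\}$ are nonempty by assumption. Every vertex of $W_{t+1}$ has an ancestor in $W_t$. König's lemma gives vertices $w_t\in W_t$, each an ancestor of the next.

For $z\in K^+$, the sequence $z(w_t)$ is eventually defined and nondecreasing. Its limit defines an additive map $\lambda:K^+\to\mathbb N\cup\{\infty\}$. We have $\lambda(X)\le\theta-1$. Since $a_0(w_t)>0$, we also have $\lambda(Y)\ge\theta$.

By (2), $\lambda(\alpha_{-g}y)\le\sup_t\lambda(\alpha_{-g}m_t)$ for each $g\in F$. The $m_t$ increase, so summing over $g$ and using (1) gives $\lambda(Y)\le\lambda(X)$. This is a contradiction. ∎

**Proposition 3.2.** *Let $C=10^k$. If $CNx\preccurlyeq Ny$ for some $N\ge1$, then $x\preccurlyeq3y$.*

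*Proof.* Write $CNx=\sum_{g\in Q_r}z_g$ with $\sum\alpha_gz_g\le Ny$ and $r\ge1$. Put $z_g=0$ for $g\notin Q_r$. Let $F_j=Q_{3^jr}$, and let $X_j,Y_j$ be the corresponding elements of Lemma 3.1. Since $F_j+F_j+Q_r\subset F_{j+1}$,
$$NY_{j+1}\ge\sum_{t\in F_{j+1}}\sum_g\alpha_{t+g}z_g\ge CNX_j .$$
Thus $Y_{j+1}\ge CX_j$. Similarly $Y_0\ge Cx$, so $Y_0\ge1$ on the remainder $x$. By Lemma 3.1 and induction, $Y_j\ge C^j$ on some $F_j$-remainder, for every $j$.

Since $|F_j|^2\le 9^{kj}(3r)^{2k}$, for large $j$ there is an $F_j$-remainder $a$ on which $Y_j\ge|F_j|^2$. At a late level, whenever $a(w)>0$,
$$\sum_{g\in F_j}\left\lfloor\frac{z_g(w)}{CN}+\frac{(\alpha_{-g}y)(w)}{|F_j|}\right\rfloor\ \ge\ x(w)+\frac{Y_j(w)}{|F_j|}-|F_j|\ \ge\ a(w).$$
So $a=\sum_{g\in F_j}a_g$, where $a_g\in K^+$ and $a_g\le z_g/(CN)+\alpha_{-g}y/|F_j|$ in $K\otimes\mathbb Q$. By unperforation, $\sum\alpha_ga_g\le2y$. Since $x-a\preccurlyeq y$, we get $x\preccurlyeq 3y$. ∎

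**Proposition 3.3.** *If $(N+1)x\preccurlyeq Nx$ for some $N\geq 1$, then $2x\preccurlyeq x$.*

*Proof.* Suppose that the hypothesis is witnessed by translations in $Q_r$, and put $U_j=\sum_{g\in Q_{jr}}\alpha_gx$. As above, $NU_{j+1}\ge(N+1)U_j$. The boxes grow polynomially, so for some $F=Q_{jr}$ we have $\sum_{g\in F}\alpha_{-g}x\ge2|F|^2x$.

At a late level, assign to each vertex $w$ some $g\in F$ with $(\alpha_{-g}x)(w)\ge2|F|x(w)$. This gives a decomposition $x=\sum x_g$ with $2|F|\alpha_gx_g\le x$ for each $g$. Summing over $g$ and cancelling $|F|$ yields $\sum\alpha_g(2x_g)\le x$. ∎

## 4. Small projections

**In §§4–6 we assume that $A$ is simple and that $B$ has no minimal projections.**

Fix a nonzero projection $p\in B$. The algebra $B$ has no nontrivial invariant ideals. Hence every element of $K^+$ is dominated by a finite sum of translates of any given nonzero element.

The weights with $\lambda([p])=1$ are therefore finite and faithful. They correspond to the invariant traces on $B$ with $\tau(p)=1$. These traces form a compact convex set $T$, possibly empty.

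**Lemma 4.1.**

(a) *For $0\ne x\in K^+$ and $L\in\mathbb N$, there is $0\neq c\in K^+$ with $Lc\preccurlyeq x$.*

(b) *For a projection $e\in B$ and $\delta>0$, there is a projection $f\le e$ in $B$ with $|\tau(2f-e)|\le\delta$ for all $\tau\in T$.*

*Proof.* (a) Write $x=x_1+x_2$ with both terms nonzero. By Riesz decomposition, some nonzero $c\le x_1$ is dominated by a translate of $x_2$. Thus $2c\preccurlyeq x$. Now iterate.

(b) By (a), choose $c\neq0$ with $\tau(c)\le\delta$ on $T$. Write $[e]=\sum_i\alpha_{g_i}x_i$ with $0\le x_i\le c$. At a late level, this expresses $[e]$ as a sum of translates of basis vectors $\epsilon_w$ with $c(w)>0$. If $n_w$ translates of $\epsilon_w$ occur, keep $\lfloor n_w/2\rfloor$ of them. Let $f\le e$ represent the sum of the kept terms. Then $0\le\tau(e-2f)\le\tau(c)$. ∎

The next lemma is usually deduced from proper outerness, following Kishimoto. We use excision of a pure state and a pigeonhole argument instead.

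**Lemma 4.2.** *For every nonzero $a\in A_+$ there is a nonzero projection $q\in B$ with $q\precsim a$.*

*Proof.* Choose decreasing nonzero projections $q_m$, with $q_m$ minimal in $B_m$. There is a state $\rho$ on $B$ with $\|q_mbq_m-\rho(b)q_m\|\to0$ for all $b\in B$. The projection $e=\inf q_m\in A^{**}$ is nonzero, and $ebe=\rho(b)e$.

If $y,y'$ are homogeneous of the same degree, then
$$(eye)^*(ey'e)=\lim_l\rho(y^*q_ly')\,e\in\mathbb Ce .$$
Likewise $(eye)(ey'e)^*\in\mathbb Ce$. So each space $eBu_ge$ has dimension at most one. Moreover,
$$\lim_m\|q_myq_m\|=\|eye\|\quad\text{for homogeneous }y. \tag{3}$$
Indeed, for $m\ge l$ we have $\|q_myq_m\|^2\le\|q_my^*q_lyq_m\|$. The right side tends to $\rho(y^*q_ly)$ as $m\to\infty$, and this tends to $\|eye\|^2$ as $l\to\infty$. The reverse inequality is clear.

Choose nonzero orthogonal projections $p_1,p_2,\dots\le p$ in $B$. By simplicity $p_lAe\ne0$. So there are homogeneous $w_l\in p_lA$ such that $v_l=w_le$ satisfies $v_l^*v_l=e$. The $v_l$ have orthogonal ranges.

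Let $y$ be homogeneous of degree $g$. For fixed $i$ we have $\sum_l\|v_l^*yv_i\|^2\le\|y\|^2$. Also, the elements $v_l^*yv_l$ form a bounded sequence in $eBu_ge$. Given $n$ and a finite set of homogeneous elements $y$, we can therefore select $n$ indices, relabelled $1,\dots,n$, for which $v_i^*yv_j\approx\delta_{ij}v_1^*yv_1$ as accurately as we wish. By (3), for large $m$ the elements $V_i=w_iq_m$ satisfy
$$V_i^*V_i\approx q_m,\qquad V_i^*yV_j\approx\delta_{ij}V_1^*yV_1 .$$
By density, this can be arranged for any finite set of $y\in A$.

Write $p=\sum_{i=1}^nx_i^*ax_i$, and apply the above to the elements $x_i^*ax_j$. Then $z=\sum x_iV_i$ satisfies $z^*az\approx V_1^*pV_1\approx q_m$. Once the total error is less than $1$, we have $q_m\precsim a$. ∎

## 5. Halving all traces invariantly

Assume that $T\ne\emptyset$. Fix a free ultrafilter $\omega$ and put $\mathcal C=(B^\sim)_\omega\cap B'$, using the norm ultrapower of the unitisation.

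The next result is a form of equivariant uniform property Γ; compare [CETWW, SW2]. Central limit arguments were used for this purpose, with $\mathcal Z$-stable coefficients, in the work of OpenAI described in [Ga]. Here $B$ may be commutative. We start from Lemma 4.1(b), and use the exponential weights familiar from online learning in place of Gaussian quadratic forms.

**Proposition 5.1.** *Let $\mathcal S\subset(pBp)_+$ be finite. There are orthogonal $G$-fixed positive contractions $c_i=(c_{i,m})_m\in\mathcal C$, $i=0,1$, such that*
$$\lim_{m\to\omega}\ \sup_{\tau\in T}\big|\tau(bc_{i,m})-\tfrac12\tau(b)\big|=0\qquad(b\in\mathcal S).$$

*Proof.* We may assume that $p\in\mathcal S$ and $0\notin\mathcal S$. Let $\Sigma$ be the set of functionals
$$\sigma(x)=\lim_{m\to\omega}\frac{\tau_m(bx_m)}{\tau_m(b)},$$
where $\tau_m\in T$ and $b$ is a translate of an element of $\mathcal S$. The denominators are bounded below, by compactness of $T$. The set $\Sigma$ is a $G$-invariant set of tracial states on $\mathcal C$.

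Put $\|x\|_2=\sup_{\sigma\in\Sigma}\sigma(x^*x)^{1/2}$, and let $J$ be the invariant ideal on which this seminorm vanishes. For each of the countably many $b$, the supremum of $|\sigma(x)|$ over the corresponding $\sigma$ equals $\lim_\omega\sup_\tau|\tau(bx_m)|/\tau(b)$. So Kirchberg's $\varepsilon$-test [KR, Lemma 3.1] applies to the norm and trace conditions below: to satisfy countably many of them exactly, it suffices to satisfy each finite subset approximately.

For $\theta>0$, put $f_\theta(t)=\max(-1,\min(1,t/\theta))$.

**Step 1.** *For every separable unital $G$-invariant C\*-subalgebra $S\subset\mathcal C$, there is a self-adjoint unitary $h\in\mathcal C\cap S'$ with $\sigma(sh)=0$ for all $s\in S$ and $\sigma\in\Sigma$.*

Call such an $h$ *fresh over $S$*. Its translates are then also fresh over $S$.

Let $e^i_{ab}$ be matrix units for $B_l$, and choose approximate halves $f^i\le e^i_{11}$ by Lemma 4.1(b). The self-adjoint unitary
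$$d_l=1-1_{B_l}+\sum_{i,a}e^i_{a1}(2f^i-e^i_{11})e^i_{1a}$$
commutes with $B_l$. We can arrange that $\sup_\tau|\tau(yd_l)|\le\|y\|/l$ for all $y\in B_l$.

Suppose that $y=ey\in B$ for some projection $e\in B$. Then $y$ can be approximated from $\bigcup B_l$ in the norm $\sup_\tau\tau(|\cdot|)$: conjugate $e$ into $\bigcup B_l$ by a unitary near $1$, and approximate $y$ in operator norm. Hence $\sup_\tau|\tau(yd_l)|\to0$ for every such $y$. This includes $y\in bB^\sim$, with $b$ as above. The sequence $(d_l)$ is also central. So $h=(d_{l(m)})_m$ works, provided $l(m)$ grows fast enough relative to representatives of a dense sequence in $S$.

**Step 2.** *We may also require $[\alpha_gh,\alpha_{g'}h]\in J$ for all $g,g'$.*

Choose $h_1,\dots,h_N$, with $N$ odd, each fresh over the algebra generated by $S$ and all translates of its predecessors. Put $X=N^{-1/2}\sum h_j$ and $h=\operatorname{sgn}X$. Then $h$ is a linear combination of nonempty products of distinct $h_j$, so it is fresh over $S$.

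Under each $\sigma$, the element $\alpha_gX$ is distributed as a normalised sum of independent fair signs. The central limit theorem gives
$$\limsup_N\|\alpha_gh-f_\theta(\alpha_gX)\|_2^2\le\theta .$$

Put $z_j=[\alpha_gh_j,\alpha_{g'}h_j]$. For $i\ne j$, the element $z_i^*z_j$ is a commutator, so $\sigma(z_i^*z_j)=0$. Hence
$$\|[\alpha_gX,\alpha_{g'}X]\|_2=\Big\|N^{-1}\sum_jz_j\Big\|_2\le2N^{-1/2}.$$
For self-adjoint $x$ with finite spectrum, decomposing $z$ by the spectral projections of $x$ gives $\|[f(x),z]\|_2\le\operatorname{Lip}(f)\|[x,z]\|_2$. Applying this twice,
$$\|[f_\theta(\alpha_gX),f_\theta(\alpha_{g'}X)]\|_2\le2\theta^{-2}N^{-1/2}.$$
Take $\theta$ small, then $N$ large, and apply the $\varepsilon$-test.

**Step 3: almost invariant martingale differences.** Choose a new sequence $h_1,h_2,\dots$ successively by Step 2. Let $D_j\subset\mathcal C/J$ be the unital C\*-algebra generated by all translates of $h_1,\dots,h_j$. It is commutative, and $\sigma(d\,\alpha_gh_j)=0$ for $d\in D_{j-1}$.

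Fix $\eta>0$. In $\mathcal C/J$, put $S_j=h_1+\dots+h_j$, with $S_0=0$, and define
$$Z_j=\sum_{g\in G}e^{-\eta|g|}\exp(\alpha_gS_j),\qquad y_j=Z_{j-1}^{-1}\sum_{g\in G}e^{-\eta|g|}\exp(\alpha_gS_{j-1})\,\alpha_gh_j .$$
The series converge in norm. The element $y_j$ is an average of the $\alpha_gh_j$ with coefficients in $D_{j-1}$. In $\alpha_sy_j$, the coefficient of each $\alpha_gh_j$ is changed by a factor between $e^{-2\eta|s|}$ and $e^{2\eta|s|}$. Hence, for $s\in G$ and $d\in D_{j-1}$,
$$\|y_j\|\le1,\qquad\sigma(d\,\alpha_sy_j)=0,\qquad\|\alpha_sy_j-y_j\|\le e^{2\eta|s|}-1. \tag{4}$$

We claim that
$$\lim_{N\to\infty}\ \sup_{\sigma\in\Sigma}\frac1N\sum_{j=1}^N\sigma(1-y_j^2)=0. \tag{5}$$
Since $h_j^2=1$, we have $Z_j=Z_{j-1}(\cosh1+y_j\sinh1)$. The function $u(t)=\log(\cosh1+t\sinh1)$ satisfies $u(\pm1)=\pm1$ and $u''\le-1/6$ on $[-1,1]$. Thus $u(t)\ge t+(1-t^2)/12$. As $Z_0\ge1$ and $\sigma(y_j)=0$,
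$$\sigma(\log Z_N)\ge\frac1{12}\sum_{j=1}^N\sigma(1-y_j^2).$$
For $0<\beta\le1$ we have $Z_N^\beta\le\sum_ge^{-\beta\eta|g|}\exp(\beta\alpha_gS_N)$. Also $\sigma(\exp(\beta\alpha_gS_N))=(\cosh\beta)^N\le e^{N\beta^2/2}$. Jensen's inequality gives
$$\sigma(\log Z_N)\le\frac1\beta\log\sum_ge^{-\beta\eta|g|}+\frac{N\beta}2 .$$
Divide by $N$, let $N\to\infty$, and then let $\beta\to0$. This proves (5).

**Step 4: conclusion.** Put $Y_j=N^{-1/2}(y_1+\dots+y_j)$. By (4), the elements $\alpha_sy_j-y_j$ are mutually orthogonal in $L^2(\sigma)$. Therefore
$$\|\alpha_sY_N-Y_N\|_2\le e^{2\eta|s|}-1 .$$
For fixed real $\xi$, Taylor's formula and (4) give, uniformly in $\sigma$,
$$\sigma(e^{i\xi Y_j})=\Big(1-\frac{\xi^2}{2N}\Big)\sigma(e^{i\xi Y_{j-1}})+O\Big(\frac{\sigma(1-y_j^2)}N\Big)+O(N^{-3/2}).$$
By (5) and Lévy's continuity theorem, the law of $Y_N$ tends to the standard Gaussian, uniformly in $\sigma$.

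Lift $f_\theta(Y_N)$ to a self-adjoint contraction $x\in\mathcal C$. As $N\to\infty$, uniformly in $\sigma$,
$$\sigma(x)=o(1),\qquad\sigma(1-x^2)\le\theta+o(1),\qquad\|\alpha_sx-x\|_2\le\theta^{-1}(e^{2\eta|s|}-1).$$
Choose $r$ large, then $\theta$ small, then $\eta$ small, and finally $N$ large. The average $|Q_r|^{-1}\sum_{s\in Q_r}\alpha_sx$ is then almost invariant in operator norm, and close to $x$ in $\|\cdot\|_2$.

The $\varepsilon$-test gives a $G$-fixed self-adjoint contraction $h\in\mathcal C$ with $\sigma(h)=0$ and $\sigma(h^2)=1$ for all $\sigma\in\Sigma$. Take $c_0=h_+$ and $c_1=h_-$. ∎

## 6. Approximately central matrix algebras

We still assume that $T\neq\emptyset$. Fix $n\ge2$, $\varepsilon>0$, and a finite set $\mathcal F$ of contractions $au_s$ with $a\in\bigcup B_l$.

Let $D$ be a $G$-C\*-algebra with an equivariant homomorphism $B\to D$. A *good pair over $D$* consists of an order zero map $\varphi:M_n\to D\rtimes G$ and a positive contraction $b\in D$ such that
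$$\|\varphi(1)-b\|<\varepsilon,\qquad\|[\varphi(e_{ij}),x]\|<\varepsilon\quad(x\in\mathcal F,\ 1\le i,j\le n).$$
The requirement $b\in D$ is what will allow us to apply §3.

**Proposition 6.1.** *For each $\tau\in T$ and $\delta>0$, there is a good pair over $B$ with $\tau(pb)>1-\delta$.*

Let $M=\pi_\tau(B)''$. It is injective and has separable predual. The action extends to $M$, and $\tau$ extends to an invariant faithful normal semifinite trace. We prove the proposition in §§6.1–6.3.

### 6.1 Reduction to summands of $M$

The following is a version of Kirchberg's $\sigma$-ideal argument; compare [KR].

**Lemma 6.2.** *Let $D$ be $B$ or an invariant direct summand of $M$. Let $\mathcal E\subset\ell^\infty(D)$ be an invariant C\*-subalgebra containing the constant sequences from $B$. Let $I\subset\mathcal E$ be an invariant closed ideal consisting of $*$-strongly null sequences.*

*Suppose that $(\varphi,b)$ is good over $\mathcal E/I$, and that $(b_m)\in\mathcal E$ is a positive contraction lifting $b$. Then for every $\delta>0$ there is a good pair $(\varphi',b')$ over $D$ with $\tau(pb')>\liminf_m\tau(pb_m)-\delta$.*

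*Proof.* Lift $\varphi$ to an order zero map $\tilde\varphi$ into $\mathcal E\rtimes G$. An approximate unit of $I$ is one for $I\rtimes G$, and convex combinations of it can be made quasicentral. So there are positive contractions $e_l=(e_{l,m})_m\in I$ with
$$\|[e_l,z]\|\to0,\qquad\|(1-e_l)z\|\to\|z+I\rtimes G\|$$
for all $z$ in the C\*-algebra generated by $\tilde\varphi(M_n)$, $(b_m)$ and $\mathcal F$.

Choose $m_l\to\infty$ so that $b_l'=(1-e_{l,m_l})b_{m_l}(1-e_{l,m_l})$ satisfies $|\tau(pb_l')-\tau(pb_{m_l})|<1/l$. Evaluate $(1-e_l)\tilde\varphi(\cdot)(1-e_l)$ at coordinate $m_l$. The resulting maps into $D\rtimes G$ are asymptotically order zero, so by (F2) they are asymptotically equal to order zero maps $\varphi_l'$. The displayed limits show that $(\varphi'_l,b'_l)$ is good for large $l$. ∎

Apply the lemma with $\mathcal E$ the bounded sequences in $B$ that converge $*$-strongly in $M$, and $I$ the null sequences. By Kaplansky's theorem, $\mathcal E/I=M$. It therefore suffices to find good pairs over $M$.

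Decompose $M$ into its type II part and its homogeneous type I parts. Realise the action on the centre of each type I part as an action on a standard measure space, and decompose further according to the stabiliser of a point. Since $G$ is abelian and has countably many subgroups, this gives countably many invariant summands.

Finitely many summands carry almost all of $\tau(p)$, and finite direct sums of good pairs are good. So it suffices to find, over each summand $D$, good pairs with $\tau(pb)$ arbitrarily close to $\tau(p1_D)$.

### 6.2 The type II summand

Here $D$ is injective of type II, so $D\cong D\bar\otimes\mathcal R$. By (F4), there are unital embeddings $\varphi_m:M_n\to D$ that are $*$-strongly asymptotically central and asymptotically invariant.

Let $au_s\in\mathcal F$, and choose a projection $e\in B$ with $a=eae$. The sequence
$$x_m=\varphi_m(e_{ij})a-a\,\alpha_s(\varphi_m(e_{ij}))$$
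is $*$-strongly null, and $(1-e)x_m(1-e)=0$. Since $\tau(e)<\infty$, it follows that $\tau(x_m^*x_m)\to0$.

Let $\mathcal E=\ell^\infty(D)$, and let $I$ be the norm closure of the ideal of sequences that tend to zero in $L^2(\tau)$. We have shown that $((\varphi_m),1)$ is good over $\mathcal E/I$. Lemma 6.2 gives the required pairs over $D$.

### 6.3 A type I summand

Now $D=L^\infty(Y,\mu)\bar\otimes B(\mathcal H)$ and $\tau=\mu\otimes\operatorname{Tr}$, with $\mu$ $\sigma$-finite. Every point of $Y$ has the same stabiliser $H\le G$.

Put $(\beta_gx)(y)=x((-g)\cdot y)$. The automorphism $\alpha_g\beta_{-g}$ fixes the centre of a type I algebra pointwise, so it is inner. Hence $\mu$ is invariant, and there are unitaries $v_g\in Du_g$ implementing $\beta_g$. For $h\in H$, the unitary $v_h$ commutes with $D$. Since $G$ is abelian,
$$v_t^*v_hv_t=\chi_{t,h}v_h\qquad(t\in G,\ h\in H)$$
for some measurable functions $\chi_{t,h}:Y\to\mathbb T$.

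Disintegrate the map $B\to D$ into representations $\pi_y$. On an invariant conull set, $\pi_y$ is nonzero and $\pi_y\circ\alpha_g$ is equivalent to $\pi_{(-g)\cdot y}$. We may also assume that $\pi_y(B)\subset\mathcal K(\mathcal H)$, because projections of $B$ have finite trace.

**Claim 1.** *If $E\subset Y$ is non-null and $L\in\mathbb N$, there are a non-null set $E_0$ and $t_1,\dots,t_L\in G$ such that the $t_i\cdot E_0$ are disjoint subsets of $E$.*

We first show that the orbit of almost every point of $E$ meets $E$ in an infinite set. Otherwise, selecting the least point of each finite intersection in a Borel linear order gives a non-null set $E'$ that meets each orbit at most once. Then
$$\int_{E'}\sum_{t\in G/H}\operatorname{rank}\pi_{t\cdot y}(p)\,d\mu(y)\le\tau(p)<\infty .$$
So, for some $y$, the nonzero representation $\bigoplus_{t\in G/H}\pi_{t\cdot y}$ sends $p$ to a finite-rank projection. Its kernel is invariant, hence zero. Thus $pBp$ is finite-dimensional, contrary to our standing assumption.

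By countability, there are therefore $t_1,\dots,t_L$, distinct modulo $H$, that all map one non-null set into $E$. Shrinking that set makes its images disjoint. This proves Claim 1.

**Claim 2.** *Let $\mathcal G$ be a finite set of elements $au_h$ with $a\in B$ and $h\in H$. Let $\kappa>0$, and let $C\subset Y$ be measurable. There is a $*$-homomorphism $\psi:M_n\to D\rtimes G$ with $\psi(1)=1_{C'}$ for some $C'\subset C$, and*
$$\|[\psi(e_{ij}),z]\|\le\kappa\qquad(z\in\mathcal G).$$
*The set $C\setminus C'$ can be made arbitrarily small for any given finite measure absolutely continuous with respect to $\mu$.*

The elements of $\mathcal G$ commute with $L^\infty(Y)$. So the estimate is preserved under finite sums of such maps $\psi$ with disjoint supports. By exhaustion, it suffices to find a nonzero $\psi$ supported in any given non-null set $E$.

In $D\rtimes G$, write each $z\in\mathcal G$ as $xv_h$, where $x\in D$ has compact values. Since $\mathcal K(\mathcal H)$ is separable, we may shrink $E$ so that each such $x$ has oscillation less than $\kappa/2$ on $E$.

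Apply Claim 1 with $L$ large, and shrink $E_0$ so that each relevant $\chi_{t_i,h}$ is nearly constant on it. By the pigeonhole principle in $\mathbb T^{\mathcal G}$, we may relabel so that
$$|\chi_{t_i,h}-\chi_{t_j,h}|<\kappa/2\quad\text{on }E_0\qquad(i,j\le n).$$
Put $V_i=v_{t_i}1_{E_0}$ and $\psi(e_{ij})=V_iV_j^*$. Then
$$V_i^*zV_i=1_{E_0}\,\beta_{-t_i}(x)\,\chi_{t_i,h}\,v_h,\qquad[V_iV_j^*,z]=V_i\,(V_j^*zV_j-V_i^*zV_i)\,V_j^* .$$
After rescaling $\mathcal G$ and $\kappa$ at the outset, we may assume $\|x\|\le1$. The commutator then has norm at most $\kappa$. This proves Claim 2.

**Towers.** We now spread these matrix units over towers, as is usual in proofs of $\mathcal Z$-stability for crossed products. Consider the finite measure $\nu(E)=\tau(p1_E)$ on $Y$. Choose $R\in\mathbb N$ and $\kappa>0$ with $\kappa+3|s|/R<\varepsilon$ for all $au_s\in\mathcal F$.

By (F5), there is a finite Borel subrelation of the orbit relation whose class $[y]$ contains $Q_R\cdot y$ for all $y$ outside a set of arbitrarily small $\nu$-measure. Put
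$$f(y)=R^{-1}\min\big(\{R\}\cup\{|g|:g\cdot y\notin[y]\}\big).$$
Then $f=1$ outside that small set, and $|f(s\cdot y)-f(y)|\le|s|/R$ everywhere. If $s\cdot y\notin[y]$, both $f(y)$ and $f(s\cdot y)$ are at most $|s|/R$.

Partition a Borel transversal of the subrelation into countably many sets $C_l$, such that $[y]=F_l\cdot y$ for $y\in C_l$. Here $F_l\subset G$ is finite and injects into $G/H$. The levels $g\cdot C_l$, $g\in F_l$, partition $Y$. Since all stabilisers equal $H$, the function $f$ has a constant value $f_{l,g}$ on each level.

Keep finitely many towers, covering almost all of $\nu$. For each of them, apply Claim 2 on $C_l$ to the finitely many elements
$$z=\alpha_{-g'}(a)u_h,\quad\text{where }au_s\in\mathcal F,\quad g,g'\in F_l,\quad h=s+g-g'\in H .$$
Call the resulting maps $\psi_l$, and define
$$\varphi=\sum_l\sum_{g\in F_l}f_{l,g}\,u_g\psi_l(\cdot)u_g^* .$$
This map has order zero, and $b=\varphi(1)$ lies in $L^\infty(Y)$. Using the measure $E\mapsto\sum_{g\in F_l}\nu(g\cdot E)$ in Claim 2, we can make $\tau(pb)$ arbitrarily close to $\nu(Y)=\tau(p1_D)$.

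Let $x=au_s\in\mathcal F$, and let $P$ be the indicator function of $\{y:s\cdot y\in[y]\}$. The bounds on $f$ give
$$\|[\varphi(e_{ij}),x(1-P)]\|\le2|s|/R .$$
The commutator $[\varphi(e_{ij}),xP]$ is the sum, over $l,g,g'$ as above, of the terms
$$u_{g'}\big(f_{l,g'}\psi_l(e_{ij})z-f_{l,g}\,z\,\psi_l(e_{ij})\big)u_g^* .$$
These terms have mutually orthogonal left supports and mutually orthogonal right supports. Each has norm at most $\kappa+|s|/R$. Hence $\|[\varphi(e_{ij}),x]\|<\varepsilon$, and $(\varphi,b)$ is good over $D$. This completes the proof of Proposition 6.1. ∎

### 6.4 All traces at once

**Proposition 6.3.** *For each $\delta>0$, there is a good pair over $B$ with $\tau(pb)>1-\delta$ for every $\tau\in T$.*

*Proof.* Let $\mathcal V\subset\operatorname{Aff}(T)$ be the uniform closure of the functions $\tau\mapsto\tau(pb)$ arising from good pairs over $B$. We show that $\mathcal V$ is convex.

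Given good pairs $(\varphi_i,b_i)$, $i=0,1$, apply Proposition 5.1 to $\{pb_0p,pb_1p\}$. The elements $c_i$ commute with $A$, since they commute with $B$ and are $G$-fixed. So
$$\varphi=c_0\varphi_0+c_1\varphi_1:M_n\to A_\omega$$
has order zero, and $b=c_0b_0+c_1b_1$ is a positive contraction in $B_\omega$.

As $c_0c_1=0$, each error in the definition of a good pair is at most the maximum of the two original errors. Lift $\varphi$ by (F2), lift $b$, and take suitable coordinates. This gives good pairs over $B$ whose functions approximate $\tau\mapsto\frac12(\tau(pb_0)+\tau(pb_1))$ uniformly. Thus $\mathcal V$ is convex.

Suppose that $\mathcal V$ misses the open convex set $\{f:\min_T f>1-\delta\}$. The Hahn–Banach theorem gives a state of $\operatorname{Aff}(T)$ that is at most $1-\delta$ on $\mathcal V$. Every such state is evaluation at some $\tau\in T$, which contradicts Proposition 6.1. ∎

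## 7. Proofs of the theorems

### Proof of Theorem A

**Case 1: $B$ has a minimal projection $e$.** Each nonzero homogeneous component of $eAe$ is spanned by a unitary. The degrees that occur form a subgroup isomorphic to $\mathbb Z^d$, and $eAe$ is a twisted group algebra of it. If $d=0$, then $A$ is elementary. Otherwise $eAe$ is a simple noncommutative torus. It is approximately divisible [BKR], and hence $\mathcal Z$-stable [TW]. So $A$ is $\mathcal Z$-stable.

In the remaining cases, the assumptions of §4 hold.

**Case 2: $T=\emptyset$.** For a nonzero projection $q\in B$, no weight takes the value $1$ at $[q]$. By (F1) and Proposition 3.3, $q$ is properly infinite in $A$. By Lemma 4.2, every nonzero hereditary subalgebra of $A$ contains an infinite projection. So $A$ is a Kirchberg algebra. It absorbs $\mathcal O_\infty$ by Kirchberg's theorem, and therefore absorbs $\mathcal Z$.

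**Case 3: $T\ne\emptyset$.** We verify (F3) for $pAp$. Fix $n\geq 2$ and a nonzero $a\in(pAp)_+$. By Lemmas 4.2 and 4.1, choose a nonzero projection $q\in B$ with $q\precsim a$, and $0\ne c\in K^+$ with $3c\preccurlyeq[q]$. Put $\delta=10^{-k}\min_T\tau(c)>0$. By (F1) and Proposition 3.2, every projection $r\in B$ satisfies
$$\max_{\tau\in T}\tau(r)<\delta\ \Longrightarrow\ [r]\preccurlyeq 3c\ \Longrightarrow\ r\precsim a. \tag{6}$$

Apply Proposition 6.3 with tolerances tending to zero and with increasing sets $\mathcal F$ whose union spans a dense subspace of $A$. Compress by $p$ and use (F2). We obtain asymptotically central order zero maps $\psi_m:M_n\to pAp$ and positive contractions $d_m\in pBp$ with
$$\|p-\psi_m(1)-d_m\|\to0,\qquad\max_{\tau\in T}\tau(d_m)\to0 .$$
As $pBp$ is AF, we may take $d_m$ to have finite spectrum. Let $r_m\in B$ be its spectral projection for $(1/4,1]$. Then $\tau(r_m)\le4\tau(d_m)$, so $r_m\precsim a$ for large $m$, by (6). For large $m$ we also have $\|p-\psi_m(1)-d_mr_m\|<1/2$.

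Let $f(t)=\min(2t,1)$. The order zero maps $f(\psi_m)$ are asymptotically central, and for large $m$,
$$p-f(\psi_m)(1)=2\big(p-\psi_m(1)-\tfrac12p\big)_+\precsim r_m\precsim a .$$
By (F3), $pAp$ is $\mathcal Z$-stable. Hence so is $A$. ∎

### Proof of Theorem B

Twisted algebras of finitely aligned $k$-graphs have AF cores by [SWW], so they satisfy the hypothesis.

Put $B=A\rtimes_\gamma\mathbb T^k$. The minimal projections of $C^*(\mathbb T^k)$ sum strictly to $1$ in the multiplier algebra of $B$, and each cuts out a corner isomorphic to $A^\gamma$. The ideals generated by these corners are AF, by Morita equivalence. AF algebras are closed under quotients, extensions and inductive limits, so $B$ is AF.

Takai duality gives $B\rtimes\mathbb Z^k\cong A\otimes\mathcal K$. A nonzero projection $p\in A^\gamma$ corresponds to a projection of $B$, also written $p$, with $pBp\cong pA^\gamma p$ and $p(B\rtimes\mathbb Z^k)p\cong pAp$.

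(1) Nuclearity and the UCT pass to crossed products by $\mathbb Z^k$. Theorem A shows that $A$ is elementary or $\mathcal Z$-stable. Simple separable unital nuclear $\mathcal Z$-stable algebras have nuclear dimension at most one [CETWW], and nuclear dimension is invariant under stable isomorphism.

(2) If $A$ has no nonzero trace, we are in Case 2 above. Otherwise $pAp$ is finite. It is then a matrix algebra or a finite simple unital $\mathcal Z$-stable algebra, so it has stable rank one [R, Theorem 6.7]. Hence so does $A$.

(3) It suffices to work in $pAp$. Since $\mathbb T^k$ is connected, the traces $\tau$ and $\tau\circ\gamma_z$ agree on projections. Real rank zero therefore forces every trace to be invariant.

Conversely, suppose that all traces are invariant. In Case 1, real rank zero holds by [BKR]. In Case 3, consider the closure of the image of $K_0(pA^\gamma p)$ in $\operatorname{Aff}T(pAp)$. By Lemma 4.1(b) it is closed under halving, so it is a real subspace. It contains the constants. It separates points, because invariant traces are determined on the AF algebra $pA^\gamma p$. Hence it is all of $\operatorname{Aff}T(pAp)$. For finite simple unital exact $\mathcal Z$-stable algebras, density of the image of $K_0$ is equivalent to real rank zero [R, Theorem 7.2].

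(4) The conditions are necessary, by (3). Suppose that they hold and that $A$ is not elementary. Then $pAp$ is $\mathcal Z$-stable, with real rank zero and stable rank one. Its $K_0$-group is simple, noncyclic, weakly unperforated and torsion-free, and has Riesz decomposition. It is therefore a simple dimension group, and its states are exactly the tracial states of $pAp$.

By the Effros–Handelman–Shen theorem, $pAp$ has the Elliott invariant of a simple unital infinite-dimensional AF algebra. That invariant classifies simple separable unital infinite-dimensional UCT algebras of finite nuclear dimension; see [TWW, Corollary D]. So $pAp$ is AF, and hence so is $A$. ∎

### Proof of Theorem C

The algebra $B=C^*(\Lambda,c)\rtimes\mathbb T^k$ is the AF algebra of the skew product $\Lambda\times_d\mathbb Z^k$; see [KP], and [PSS1] for the twisted case. The monoid $K_0(B)^+$ has generators $(v,g)\in\Lambda^0\times\mathbb Z^k$ and relations
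$$(v,g)=\sum_{\mu\in v\Lambda^m}(s(\mu),g+m).$$
The dual action translates the second coordinate. So weights are exactly extended graph traces. Under Takai duality, the projection $q\in B$ representing $(v,0)$ corresponds to $p_v$ tensored with a rank-one projection.

If no weight takes the value $1$ at $[q]$, then (F1) and Proposition 3.3 show that $q$, and hence $p_v$, is properly infinite.

Conversely, such a weight defines an invariant trace on the invariant ideal of $B$ generated by $q$. Composing with the canonical conditional expectation gives a tracial state on $q(B\rtimes\mathbb Z^k)q$. So $p_v$ is not properly infinite. ∎

For strongly aperiodic $\Lambda$, the algebra $C^*(\Lambda)$ is purely infinite exactly when all its vertex projections are properly infinite [PSS2]. By Theorem C, this happens exactly when every extended graph trace takes only the values $0$ and $\infty$.
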